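\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ind}{Ind}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[teo]{Definition}
\newtheorem{obs}[teo]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Optimal bounds for Hecke matrices of cusp forms]{Optimal bounds for the Hecke matrices of cusp forms on split classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
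\begin{abstract}
We find the exact size of the largest eigenvalue of a Hecke matrix in the cuspidal spectrum of the split groups $SO_{2n}$, $SO_{2n+1}$ and $Sp_{2n}$, for every $n\ge4$ and every number field $F$. For $SO_{2n}$ it is $q^{\lfloor n/2\rfloor-1}$ if $F$ has a real place, and $q^{\lfloor\sqrt{2n}\rfloor-1}$ if $F$ is totally imaginary and $n\ne5$. This gives the exact size of the largest $SL_2$-block in a cuspidal Arthur parameter. The proof needs neither Arthur's classification nor any condition on ramification. Next, granting that classification, we show that every non-trivial block of an everywhere unramified cusp form forces a central $L$-value to vanish. For such forms on $SO_{2n}$ the exponent is then less than $\sqrt{2n/3}$, over any number field.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $F$ be a number field with adele ring $\A$, and let $G$ be one of the split groups $SO_{2n}$, $SO_{2n+1}$, $Sp_{2n}$. In Arthur's description \cite{Ar}, the discrete constituents of $L^2(G(F)\backslash G(\A))$ are grouped according to parameters
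\begin{equation}\label{param}
\psi=\tau_1\otimes sp_{b_1}\boxplus\cdots\boxplus\tau_r\otimes sp_{b_r}.
\end{equation}
Here $\tau_i$ is a self-dual cuspidal representation of $GL_{a_i}$ and $sp_b$ is the irreducible representation of $SL_2(\C)$ of degree $b$. The description does not say which blocks $sp_b$ are compatible with cuspidality, and these blocks govern the size of Hecke eigenvalues. If $\pi_v$ is unramified at a finite place with residue field of order $q$, let $t(\pi_v)$ be its Hecke matrix in the standard representation of the dual group. Put
\[
e(\pi_v)=\max\{\log_q|t| : t\text{ an eigenvalue of }t(\pi_v)\},\qquad
\theta(G,F)=\sup_{\pi\text{ cuspidal}}\ \sup_v\ e(\pi_v).
\]
To find $\theta(G,F)$ is a form of the generalized Ramanujan problem, see \cite{Sar}.

Duke, Howe and Li \cite{DHL} obtained bounds in the symplectic case from the non-existence of singular cusp forms \cite{Li}. Paniagua-Taboada \cite{PT} carried this method over to $SO_{2n}$, $n$ even. He proved that a parameter with a block $sp_b$, $b>n+1$, is not cuspidal, and he also treated $b=n+1$. Assuming Arthur's results, he obtained $e(\pi_v)\le\frac n2-1+\frac1{n^2+1}$ for everywhere unramified cusp forms. For $Sp_{2n}$, Jiang and Liu \cite{JL} saw that more parameters are excluded when $F$ is totally imaginary. For such $F$ and odd $n\ge5$ they proved, using \cite{Ar}, the bound $\frac{n-1}2$, and they asked whether it is sharp. For even $n$ they observed that the representations of \cite{PSR} attain $\frac n2$; these come from an anisotropic form in $n$ variables, and so need a real place when $n>4$. All the bounds known to us are linear in $n$.

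Our main result, Theorem \ref{main}, is that for $n\ge4$ the supremum $\theta(G,F)$ is attained and has the following value.
\begin{equation}\label{table}
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|c}
G&F\text{ has a real place}&F\text{ is totally imaginary}\\\hline
SO_{2n}&\lfloor n/2\rfloor-1&\lfloor\sqrt{2n}\rfloor-1\quad(\text{but }1\text{ if }n=5)\\
SO_{2n+1}&\lfloor n/2\rfloor-\frac12&\lfloor(\sqrt{8n+1}-1)/2\rfloor-\frac12\\
Sp_{2n}&\lfloor n/2\rfloor&\lfloor\sqrt{2n+1}\rfloor-1
\end{array}
\end{equation}
The result is unconditional. Some restriction on $n$ is to be expected, since for $Sp_2$ the question is the Ramanujan problem for $GL_2$.

In {\sc section 2} we attach a nilpotent element to a cusp form, by a theorem of Gomez, Gourevitch and Sahi, and we estimate its Jordan type from both sides. The plan of comparing two such estimates, and the use of the fact that anisotropic forms over a totally imaginary field have dimension at most $4$, come from \cite{JL}. Our local estimate is a variant of results of \cite{MW87} and \cite{JL2}; we prove it directly by Mackey theory.

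In {\sc section 3} we deduce the upper bound. The classification of the unramified unitary dual takes the place of Arthur's classification.

{\sc Section 4} prepares the local theta correspondences. In {\sc section 5} we construct cusp forms which attain the bound. The construction descends from that of Howe and Piatetski-Shapiro \cite{HPS}; iterated theta lifts were used for unipotent representations by M\oe glin \cite{Mo94}.

Finally, in {\sc section 6} we return to the everywhere unramified forms of \cite{PT}. Granting Arthur's classification, we replace the exponent $\frac n2-1+\frac1{n^2+1}$ by $\sqrt{2n/3}$ over every number field, $\Q$ included. We do not claim that this last bound is optimal.

\section{Singular parameters}
\subsection{Notations and conventions}
We assume $n\ge4$. Let $V$ be the standard representation of $G$. We give $\fg\subset\mathrm{End}(V)$ the trace form, and we fix a non-trivial character $\xi$ of $F\backslash\A$. The following table defines $N$ (the size of the Hecke matrix), $\varepsilon$, $\delta$, the \emph{good} integers, and $b_0$.
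\[
\begin{array}{c|ccccc}
G&N&\varepsilon&\delta&\text{good}&b_0\\\hline
SO_{2n}&2n&1&0&\text{odd}&n-1\\
SO_{2n+1}&2n&1&1&\text{even}&n\\
Sp_{2n}&2n+1&-1&0&\text{odd}&n+1
\end{array}
\]
Write $x_+=\max(x,0)$ and $s(b)=\sum_{i\ge0}(b-2i)_+$. Thus $s(b)=\lfloor(b+1)^2/4\rfloor$ for $b\ge-1$.

\begin{defn}
A good integer $b$ is \emph{allowed} if $b\le b_0$ and if, in case $F$ is totally imaginary, also $s(b)\le N$. We denote by $\beta=\beta(G,F)$ the largest allowed integer.
\end{defn}

We have $\beta\ge3+\delta$, and $(\beta-1)/2$ is the number in \eqref{table}.

The \emph{string} $z[m]$ is the set $\{zq^{(m-1)/2},zq^{(m-3)/2},\dots,zq^{(1-m)/2}\}$. A \emph{pair of length $m$} is a multiset $z[m]\cup z^{-1}[m]$. A \emph{single of length $b$} is a string $\eta[b]$ with $\eta=\pm1$ and $b$ good.

For a nilpotent $f\in\fg$ define $c_j=c_j(f)$ by $c_1+\dots+c_j=\dim\ker f^j$. Choose an $\mathfrak{sl}_2$-triple containing $f$, with semisimple element $h$, such that $f\in\fg_{-2}$ for the grading by $h$. The Fourier coefficient attached to $f$ is taken along $U_f=\exp\fg_{\ge2}$, against $\xi_f(\exp A)=\xi(\tr fA)$.

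\subsection{Mackey theory}
In this subsection the ground field is a non-archimedean completion of $F$, and $G$ has any rank. It may also be a metaplectic group, which splits canonically over unipotent subgroups.

Let $\cZ\subset\fg$ be stable under conjugation. A smooth representation $\rho$ is \emph{carried by} $\cZ$ if the following holds. Whenever $U$ is a unipotent algebraic subgroup, $f\in\fg$ is orthogonal to $[\fu,\fu]$, and the twisted Jacquet module $\rho_{U,\xi_f}$ is non-zero, the set $f+\fu^\perp$ meets $\cZ$. This property passes to subquotients, by exactness. A character is carried by $\{0\}$.

\begin{lema}\label{mackey}
\begin{enumerate}
\item If $\rho$ is carried by $\cZ$, $f$ is nilpotent and $\rho_{U_f,\xi_f}\ne0$, there is $z\in\cZ$ with $\dim\ker f^j\ge\dim\ker z^j$ for all $j$.
\item The Weil representation of a symplectic or metaplectic group attached to a quadratic space $V'$ is carried by the elements of rank at most $\dim V'$.
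\item Let $P$ be a parabolic subgroup with Levi factor $\prod GL_{m_i}\times G_0$ and nilradical $\fn$. Let $\chi$ be a character of $P$ and let $\rho_0$ be a representation of $G_0$ carried by $\cZ_0$. Then $\Ind_P^G(\chi\otimes\rho_0)$ is carried by the conjugates of $\cZ_0+\fn$.
\end{enumerate}
\end{lema}
\begin{proof}
(1) Take $z\in\cZ\cap(f+\fg_{\ge-1})$. Then $t^2\mathrm{Ad}(t^h)z\to f$ as $t\to0$, and ranks cannot increase in the limit.

For (2) and (3) we use \cite[6.9 and 6.15]{BZ}: if an equivariant sheaf on a variety with an algebraic $U$-action has a non-zero $(U,\xi_f)$-equivariant distribution, then so has its restriction to some orbit.

(2) The group $U$ stabilizes a Lagrangian $L$ of $\mathbb V=V\otimes V'$. The Weil representation consists of the compactly supported sections of a line bundle on $\mathbb V/L$. If $A\in\fu$ and $Ay\in L$, then $\exp A$ acts on the fibre at $y$ by $\xi(\frac12\langle Ay,y\rangle)$, the sign of the form being suitably chosen. Hence there is $y$ such that
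\begin{equation}\label{moment}
\tr fA=\tfrac12\langle Ay,y\rangle
\end{equation}
for all $A$ in $\fu_y=\{A\in\fu:Ay\in L\}$. Adding $x\in L$ to $y$ adds $\langle Ay,x\rangle$ to the right side. Since $\fu/\fu_y$ injects into $\mathbb V/L=L^*$, we can choose $x$ so that \eqref{moment} holds on all of $\fu$. Regard the new $y$ as a map $V'\to V$. The right side of \eqref{moment} is then $\tr zA$, where $z$ is a multiple of $yy^*$, and $z$ has rank at most $\dim V'$.

(3) After conjugating $P$, we may assume that $\rho_0$, inflated to $P$, has a non-zero $(U\cap P,\xi_f)$-equivariant functional. So the form $A\mapsto\tr fA$ on $\fu\cap\fp$ factors through the image of $\fu\cap\fp$ in $\fg_0$, and there it is represented by some $z_0\in\cZ_0$. Therefore $f-z_0\in(\fu\cap\fp)^\perp=\fu^\perp+\fn$.
\end{proof}

\begin{prop}\label{lower}
Let $\pi_v$ be an irreducible unramified representation of $G(F_v)$ with $(\pi_v)_{U_f,\xi_f}\ne0$. Suppose that the eigenvalues of $t(\pi_v)$ contain, disjointly, pairs of lengths $m_1,\dots,m_r$ and possibly one single $\eta[b]$. Then the sum of any $j$ terms of the list
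\[
m_1,\,m_1,\,\dots,\,m_r,\,m_r,\quad b+\varepsilon
\]
is at most $c_1+\dots+c_j$. The last term is omitted if there is no single.
\end{prop}
\begin{proof}
The eigenvalue $-1$ has even multiplicity in $t(\pi_v)$, and so has the eigenvalue $1$ unless $G=Sp_{2n}$. It follows that $\pi_v$ is a subquotient of a representation $\Ind_P^G(\chi\otimes\rho_0)$, where $P$ has Levi factor $\prod GL_{m_i}\times GL_1^k\times G_0$ and $(G_0,\rho_0)$ is as follows. For $SO_{2n}$ we may have to apply the outer automorphism, which does not change the $c_j$.
\begin{itemize}
\item If there is no single, $G_0$ is trivial.
\item If $G$ is orthogonal, $G_0=SO_{b+1}$, and $\rho_0$ is trivial or the unramified quadratic character of the spinor norm, according to $\eta$.
\item If $G$ is symplectic and $\eta=1$, then $G_0=Sp_{b-1}$ and $\rho_0$ is trivial.
\item If $G$ is symplectic and $\eta=-1$, then $G_0=Sp_{b+1}$, and $\rho_0$ is the Weil representation attached to the norm form of the unramified quadratic extension. Evaluation at $0$ maps $\rho_0$ to the Siegel principal series, and shows that it has an unramified subquotient with Hecke matrix $(-1)[b]\cup\{-1,1\}$.
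\end{itemize}
By Lemma \ref{mackey}, $\dim\ker f^j\ge\dim\ker z^j$ for some $z$ which preserves a flag of $V$. This $z$ acts by zero on two graded pieces of dimension $m_i$ for each $i$. If there is a single, its kernel on the middle piece has dimension at least $b+\varepsilon$. Now, for a $z$-stable subspace $V_1\subset V$ and $i,j\ge0$,
\[
\dim\ker z^{i+j}\ge\dim\ker(z|_{V_1})^i+\dim\ker(z|_{V/V_1})^j .
\]
Applying this along the flag gives the result.
\end{proof}

\subsection{The nilpotent element of a cusp form}
We use the following theorem \cite[Theorem 8.0.3(ii)]{GGS}.

\begin{teo}[Gomez--Gourevitch--Sahi]\label{ggs}
Let $\pi$ be a cuspidal representation of $G(\A)$. Let $f\in\fg(F)$ be nilpotent, with orbit maximal among those whose Fourier coefficient does not vanish on $\pi$. Then $f$ lies in no proper Levi subalgebra defined over $F$.
\end{teo}

\begin{prop}\label{upper}
Let $f$ be as in Theorem \ref{ggs}.
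\begin{enumerate}
\item If $G$ is orthogonal, $c_1\le\beta+1$ and $c_1+c_2+c_3\le3\beta-1$.
\item If $G$ is symplectic, $c_1\le\beta$ and $c_1+c_2+c_3\le3\beta-2$.
\end{enumerate}
In both cases $c_1+c_2\le2\beta$.
\end{prop}
\begin{proof}
Write $V=\bigoplus Q_j\otimes sp_j$ under the $\mathfrak{sl}_2$-triple, so that $\dim Q_j=c_j-c_{j+1}$. The centralizer of the triple contains no non-trivial split torus. Hence every non-zero $Q_j$ is an anisotropic quadratic space. In particular $Q_j=0$ for even $j$ if $G$ is orthogonal, and for odd $j$ if $G$ is symplectic. If $F$ is totally imaginary, $\dim Q_j\le4$ by the Hasse--Minkowski theorem. We also use the inequality
\begin{equation}\label{sum}
2\sum_{i\ge0}(b-1-4i)_+\ge s(b)-1+\delta\qquad(b\text{ good}).
\end{equation}
It holds because $2x_+=(x+1)_++(x-1)_+$ for every integer $x\ne0$.

(1) Here $c_{2i}=c_{2i+1}$, and $c_1=b+1$ with $b$ good. The kernel of $h$ in $V$ has dimension $c_1$, is Witt equivalent to $V$, and contains a multiple of each $Q_j$. As $V$ is split,
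\begin{equation}\label{half}
\dim Q_j\le\lceil c_1/2\rceil .
\end{equation}
So $c_2\ge\lfloor c_1/2\rfloor$ and $2n+\delta\ge c_1+2c_2\ge2c_1-\delta$, which says that $b\le b_0$. If $F$ is totally imaginary, \eqref{sum} gives
\[
N+\delta=\dim V\ge b+1+2\sum_{i\ge0}(b-3-4i)_+\ge b+s(b-2)+\delta=s(b)+\delta .
\]
Thus $b$ is allowed, and $c_1\le\beta+1$.

Suppose that $c_1+2c_2\ge3\beta$. Since $c_2\le c_1\equiv\beta+1\pmod2$, we have $c_1=\beta+1$ and $c_2\ge\beta$. We show that $\beta+2$ is allowed, which is absurd. The condition $\beta+2\le b_0$ means $\dim V\ge2\beta+6-\delta$. It follows from $\dim V\ge3\beta+1$ unless $\beta=3$. In that case $c_1=4$, so \eqref{half} gives $c_4=c_5\ge1$ and $\dim V\ge12$, as required. If $F$ is totally imaginary, then moreover
\[
\dim V\ge\beta+1+2\beta+2\sum_{i\ge1}(\beta-4i)_+\ge s(\beta+2)+1 .
\]

(2) Here $c_{2i-1}=c_{2i}$. Let $b$ be the odd integer with $b-1\le c_1\le b$. From $2c_1\le2n$ we get $b\le b_0$. If $F$ is totally imaginary, \eqref{sum} gives $2n\ge s(b)-1$. So $b$ is allowed and $c_1\le\beta$.

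If $2c_1+c_3\ge3\beta-1$, then $c_1=\beta$ and $c_3\ge\beta-1$. Hence $n\ge2\beta-1$ and $\beta+2\le b_0$. If $F$ is totally imaginary, \eqref{sum} gives $N\ge2\beta+s(\beta)\ge s(\beta+2)$. Again $\beta+2$ would be allowed.

The last assertion follows from $2(c_1+c_2)=c_1+(c_1+c_2+c_3)$ in case (1), and from $c_1=c_2$ in case (2).
\end{proof}

\section{Hecke operators}
The unramified unitary dual was determined by Barbasch \cite{Bar} and by Mui\'c and Tadi\'c. We need only the following part of \cite[Theorems 5-8, 5-10, 5-14 and Definition 5-13]{MT}, which are recalled in \cite[\S3]{JL2}. For $SO_{2n}$ one applies it to the unramified constituent of the representation induced to $O_{2n}$.

\begin{teo}[Barbasch, Mui\'c--Tadi\'c]\label{mt}
Let $\pi_v$ be irreducible, unramified and unitary. The eigenvalues of $t(\pi_v)$ can be partitioned into singles and pairs in such a way that each pair $z[m]\cup z^{-1}[m]$ has $|z|=q^\alpha$ with $0\le\alpha<1$, and:
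\begin{enumerate}
\item if $m$ is not good, then $\alpha<\frac12$;
\item if $m$ is good and $\alpha>0$, the partition contains a single or a second pair of length $m$.
\end{enumerate}
\end{teo}

\begin{teo}\label{bound}
Let $\pi$ be a cuspidal representation of $G(\A)$. At every finite place where $\pi_v$ is unramified, $e(\pi_v)\le(\beta-1)/2$.
\end{teo}
\begin{proof}
Take $f$ as in Theorem \ref{ggs}. The global Fourier coefficient shows that $(\pi_v)_{U_f,\xi_f}\ne0$. We apply Propositions \ref{lower} and \ref{upper} to the partition of Theorem \ref{mt}.

A single of length $b$ satisfies $b+\varepsilon\le c_1$. Since $b\equiv\beta\pmod2$, this gives $b\le\beta$.

A pair of length $m$ satisfies $2m\le c_1+c_2\le2\beta$, and contributes $\frac{m-1}2+\alpha$ to $e(\pi_v)$. This is less than $\frac{\beta-1}2$ if $m\le\beta-2$, because $\alpha<1$. It is also less if $m=\beta-1$, because then $\alpha<\frac12$. Let $m=\beta$. If $\alpha>0$, there is a single or a second pair of length $\beta$. So $c_1+c_2+c_3$ is at least $3\beta$ for orthogonal $G$, and at least $3\beta-1$ for symplectic $G$. This contradicts Proposition \ref{upper}. Hence $\alpha=0$.
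\end{proof}

\begin{cor}\label{blocks}
Let $\pi$ be a cuspidal representation of $G(\A)$.
\begin{enumerate}
\item If almost all Hecke matrices of $\pi$ are those of a parameter \eqref{param}, then $b_i\le\beta$ for all $i$. If $G=SO_{2n}$ and $a_i\ge2$, then also $b_i\le3n/4$.
\item Let $G=SO_{2n}$ and let $\pi_v$ be unramified. The eigenvalue $\lambda_v$ of the Hecke operator of $\mathrm{diag}(\varpi,1,\dots,1,\varpi^{-1})$ satisfies $|\lambda_v|\le2n\,q^{\,n-1+(\beta-1)/2}$.
\end{enumerate}
\end{cor}
\begin{proof}
(1) As $\tau_i$ is self-dual, $e(\pi_v)\ge(b_i-1)/2$ for almost all $v$. If $a_i\ge2$, choose such a $v$ at which the central character of $\tau_i$ is trivial. Then $t(\pi_v)$ contains a pair of length $b_i$. For $SO_{2n}$ we get $4b_i\le2(c_1+c_2)=c_1+(c_1+c_2+c_3)\le n+2n$.

(2) The cocharacter is minuscule, so $\lambda_v=q^{n-1}\tr t(\pi_v)$.
\end{proof}

In particular the parameter $\tau\otimes sp_n$, with $\tau$ on $GL_2$, has no cuspidal member for $SO_{2n}$. In \cite[\S7]{PT} this was deduced from Arthur's multiplicity formula in the everywhere unramified case.

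\section{Local results}
\subsection{Theta correspondence}
Let $X,Y$ be non-degenerate spaces, one quadratic and one symplectic. Let $\delta\in\{0,1\}$ be the parity of the dimension of the quadratic one. We write $G(X)$ for the full isometry group of $X$, replaced by the metaplectic group if $X$ is symplectic and $\delta=1$. We write $\omega_{X,Y}$ for the Weil representation, and $H$ for a hyperbolic plane of either type. Put
\[
N(Y)=\begin{cases}\dim Y-\delta&\text{if $Y$ is quadratic,}\\ \dim Y+1-\delta&\text{if $Y$ is symplectic.}\end{cases}
\]
The \emph{jump} of $(X,Y)$ is $j=N(Y)-N(X)$, and its \emph{defect} is $N(Y)-s(j)$.

In the rest of this section the field is non-archimedean. A representation of $G(X)$ \emph{occurs with} $Y$ if it is a quotient of $\omega_{X,Y}$. It then occurs with all larger members of the Witt tower of $Y$, and so has a \emph{first jump} in each tower. Two quadratic towers are \emph{adjacent} if they differ by the anisotropic space of dimension $4$. We use two known facts.

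\begin{itemize}
\item[(L1)] \cite[Theorem 1.10]{SZ}. Let $\sigma$ be an irreducible representation of $G(X)$. If $X$ is symplectic, the first jumps of $\sigma$ in two adjacent towers have sum $2$. If $X$ is quadratic, the first jumps of $\sigma$ and $\sigma\otimes\det$ have sum $2$.
\item[(L2)] \cite{Ku}, \cite[Chapter 3, IV.4]{MVW}. The lift of a supercuspidal representation is irreducible and supercuspidal at its first occurrence, and it is not supercuspidal at any later one.
\end{itemize}

Call $(X,Y)$ \emph{cuspidal} if some supercuspidal representation of $G(X)$ first occurs with $Y$. By (L2) this relation is symmetric in $X$ and $Y$.

\begin{prop}\label{pairs}
Let $b\ge3$. There are cuspidal couples $(X,Y)$ of jump $b$ of each of the following kinds:
\begin{enumerate}
\item $Y$ is quadratic and the defect is at most $1$;
\item if $b$ is odd, $Y$ is symplectic and the defect is at most $1$;
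\item $Y$ is split quadratic, and the defect is $0,3,2,4,2,3,0,0$ according as $b\equiv0,1,\dots,7\pmod8$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $(X,Y)$ be cuspidal of jump $j\ge-1$. Some supercuspidal representation of $G(Y)$ has first jump $-j$ in the tower of $X$. By (L1) we obtain a cuspidal couple $(Y,X')$ of jump $j+2$. If $X$ is quadratic, $X'$ lies in the adjacent tower. Call this a \emph{step}. It preserves the defect, since $s(j+2)=s(j)+j+2$.

Let $A_i$ be an anisotropic quadratic space of dimension $i\le4$, and $W_{2r}$ the symplectic space of dimension $2r$. The couples $(W_0,A_i)$, $1\le i\le4$, are cuspidal, with jumps $0,1,2,3$ and defects $0,1,0,0$. An even number of steps gives (1). An odd number of steps from $(W_0,A_2)$ and $(W_0,A_4)$ gives (2).

The couples $(A_3,W_2)$ and $(A_4,W_2)$ are cuspidal: take a non-trivial constituent of $\cS(A_i)$ under the compact group $O(A_i)$. So is $(A_4,W_4)$. Indeed, an element of $SO(A_4)$ without eigenvalue $\pm1$ has its centralizer in $SO(A_4)$, so its $O(A_4)$-class splits. Hence some irreducible representation of $SO(A_4)$ is not $O(A_4)$-invariant. Inducing it gives an irreducible $\sigma\simeq\sigma\otimes\det$, whose first jump is $1$ by (L1).

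Now $(W_0,A_1)$ has jump $0$, and $A_1$ is split. One step from $(A_4,W_2)$, $(A_3,W_2)$, $(A_4,W_4)$ gives split $Y$ with jumps $1,2,3$ and defects $3,2,4$. Two steps from $(W_2,A_3)$, $(W_2,A_4)$, $(W_0,A_3)$, $(W_0,A_4)$ give split $Y$ with jumps $4,5,6,7$ and defects $2,3,0,0$. Four further steps add $8$ to the jump and return to the same tower. This proves (3).
\end{proof}

\subsection{Bernstein components}
We use the decomposition of \cite{Be}, which holds equally for orthogonal and metaplectic groups.

\begin{lema}\label{planes}
Let $(X_0,Y_0)$ be cuspidal, and put $X=X_0\oplus H^r$ and $Y=Y_0\oplus H^r$. There is a Bernstein component $\fs$ of $G(X)$ such that the $\fs$-part of $\omega_{X,Y}$ is non-zero, while that of $\omega_{X,Y'}$ is zero for every smaller $Y'$ in the tower of $Y$.
\end{lema}
\begin{proof}
Let $\sigma_0$ be a supercuspidal representation of $G(X_0)$ which first occurs with $Y_0$. Let $\mu$ be a character of $GL_1$ with $\mu^2$ ramified, and let $\fs$ be the component of $\mu^{\otimes r}\otimes\sigma_0$. Consider the Jacquet module of $\omega_{X,Y'}$ with respect to $GL_r\times G(X_0)$. By \cite[Theorem 2.8]{Ku} it has a filtration with pieces indexed by the integers $i\le r$ such that $Y'=Y'_i\oplus H^i$ for some $Y'_i$. The $i$-th piece is induced from
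\[
\chi_i\otimes\cS(GL_i)\otimes\omega_{X_0,Y'_i},
\]
where $\chi_i$ is a character of $GL_{r-i}$ with unramified square. Only $i=r$ can contribute to the inertial class of $\mu^{\otimes r}\otimes\sigma_0$. It does so exactly when $\sigma_0$ occurs with $Y'_r$.
\end{proof}

\begin{lema}\label{aux}
Suppose that the residue field is large and of odd order, that $\dim X\ge3$, and that $(X,Y)$ has jump at least $3$. Then some supercuspidal representation of $G(X)$ occurs with $Y$. If $X$ is symplectic, it can be taken generic.
\end{lema}
\begin{proof}
If $X$ is quadratic, take any supercuspidal $\sigma$. By (L1), either $\sigma$ or $\sigma\otimes\det$ has first jump at most $1$.

If $X=W_{2m}$, take a generic supercuspidal $\sigma$, for instance one of depth zero. If $\sigma$ does not occur with $Y$, then by (L1) it occurs with a space of dimension at most $2m-2$. By Lemma \ref{mackey}(1) and (2), a regular nilpotent element of $\mathfrak{sp}_{2m}$ would have rank at most $2m-2$. But its rank is $2m-1$.
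\end{proof}

\section{The construction of extremal cusp forms}
\subsection{Globalization}
Now $X$ and $Y$ are defined over $F$. For an irreducible cuspidal representation $\sigma$ of $G(X)$, let $\Theta_Y(\sigma)$ be the span of the integrals of the theta kernels $\vartheta_\phi(g,h)$ against the functions $\overline{\varphi(g)}$, $\varphi\in\sigma$. If $\Theta_Y(\sigma)\ne0$, each $\sigma_v$ occurs with $Y_v$. We recall two facts.

\begin{itemize}
\item[(G1)] \cite{Ra84}. We have $\Theta_Y(\sigma)\ne0$ if the Witt index of $Y$ is at least $\dim X$. The first non-zero lift in a tower is cuspidal. For each irreducible constituent $\pi$ of that lift, $\sigma_v\otimes\pi_v$ is a quotient of the local Weil representation.
\item[(G2)] \cite{Ra82}, \cite{Ku}. If moreover $Y$ is split or symplectic and the jump is $b\ge1$, then $t(\pi_v)$ contains a single of length $b$ for almost all $v$.
\end{itemize}

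Say that $Y$ has property $(P_b)$ if there are $X$ and $\sigma$ such that $(X,Y)$ has jump $b$ and $\Theta_Y(\sigma)$ is non-zero and cuspidal. When $Y$ is split quadratic, we restrict automorphic forms to $SO(Y)$. So, by (G2), $(P_b)$ provides a cuspidal representation of the connected group with $e(\pi_v)\ge(b-1)/2$ for almost all $v$.

\begin{lema}\label{glob}
Let $S$ be a finite set of places. For $v\in S$ let $C_v$ be a Bernstein component of $G(X_v)$, or an irreducible representation if $G(X_v)$ is compact. Suppose that the $C_v$-part of $\omega_{X_v,Y_v}$ is non-zero for all $v\in S$. Suppose also that $X$ is anisotropic, or that some $C_v$ is supercuspidal. Then there is a cuspidal $\sigma$ with $\Theta_Y(\sigma)\ne0$ and $\sigma_v\in C_v$ for all $v\in S$.
\end{lema}
\begin{proof}
Work in a Schr\"odinger model defined over $F$, so that $\vartheta_\phi(1,1)=\sum_y\phi(y)$, a sum over rational points. For $v\in S$ take $\phi_v\ne0$ in the $C_v$-part. By weak approximation there is a rational $y_0$ at which none of these functions vanishes. Complete them to $\phi=\otimes\phi_v$ with $\phi(y_0)\ne0$. At one finite place outside $S$, let $\phi_v$ be the characteristic function of a shrinking neighbourhood of $y_0$. Then $\vartheta_\phi(1,1)$ tends to a non-zero limit.

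The function $\vartheta_\phi(\cdot,1)$ is cuspidal by the last hypothesis, and it has uniform moderate growth. It is therefore rapidly decreasing \cite[I.2]{MW95}. Take for $\sigma$ any irreducible cuspidal representation on which it has a non-zero projection.
\end{proof}

\begin{cor}\label{locglob}
Let $v_1$ be a finite place and $(X_0,Y_0)$ a cuspidal couple over $F_{v_1}$ of jump $b\ge3$. If $Y_{v_1}\simeq Y_0\oplus H^r$ and $\dim X_0+2r\ge3$, then $Y$ has property $(P_b)$.
\end{cor}
\begin{proof}
Choose $X$ with $X_{v_1}\simeq X_0\oplus H^r$. Apply Lemma \ref{glob}, with the component of Lemma \ref{planes} at $v_1$ and the representation of Lemma \ref{aux} at another place. The lifts to the smaller members of the tower vanish because of the place $v_1$. Now use (G1).
\end{proof}

\subsection{Totally imaginary fields}
\begin{prop}\label{imag}
If $F$ is totally imaginary, some space $Y$ with connected isometry group $G$ has property $(P_\beta)$.
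\end{prop}
\begin{proof}
Write $b=\beta$ and $d=N-s(b)\ge0$. For a given jump and a given type of $Y$, all defects have the same parity. So Corollary \ref{locglob} applies as soon as Proposition \ref{pairs} gives a couple of the right kind with defect at most $d$. Its condition on dimensions holds because $b\le b_0$ gives $\dim X\ge n$. In the odd orthogonal case we choose the discriminant of $Y$ to match that of $Y_0$.

By Proposition \ref{pairs}(2) this settles the symplectic case. Let $G$ be orthogonal. Proposition \ref{pairs}(3) settles the cases $d\ge3$ and the cases $b=6,7,8$. It also settles $b=3,4,5$, since then $d\ge4,2,3$ respectively; we use $n\ge4$, and $n\ge6$ when $b=5$.

There remains the case $b\ge9$, $d\le2$. Let $Y$ be split with $SO(Y)=G$, and fix two finite places $v_1,v_2$. By weak approximation choose a quadratic space $V'$ with $\dim V'\equiv\delta\pmod2$ and $N(V')=s(b-4)+d$, such that:
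\begin{itemize}
\item $V'_{v_1}\simeq Y_0\oplus H^r$, where $(X_0,Y_0)$ is given by Proposition \ref{pairs}(1) with jump $b-4$;
\item the tower of $V'_{v_2}$ is adjacent to that of $Y_{v_2}$.
\end{itemize}
By Corollary \ref{locglob}, $V'$ has property $(P_{b-4})$. Let $\pi'$ be an irreducible constituent of the corresponding cuspidal lift to $O(V')$. Its local components occur with jump $4-b$.

Twist $\pi'$ by $\det$ at exactly two finite places; the result is again automorphic and cuspidal. By (L1), its first non-zero lift has jump $b'\ge b-2$. Let $\sigma$ be an irreducible constituent of that lift. Then $\sigma_{v_2}$ occurs with $V'_{v_2}$, with jump $-b'$. By (L1) again, the first non-zero lift of $\sigma$ in the tower of $Y$ is to a space $Y''$ with jump $b''\ge b'+2$.

The space $Y''$ is split, of rank at least $n$, and has property $(P_{b''})$. Theorem \ref{bound} for $SO(Y'')$ gives $s(b'')\le N(Y'')=N(V')+b'+b''$. Therefore
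\[
s(b''-4)=s(b'')-b''-(b''-2)\le N(V')=s(b-4)+d<s(b-2).
\]
As $b''\equiv b\pmod2$ and $b''\ge b$, we get $b''=b$ and $b'=b-2$. Hence $N(Y'')=s(b)+d=N$, that is, $Y''=Y$.
\end{proof}

\subsection{Fields with a real place}
Let $Z$ be the highest root subgroup of $Sp_{2m}$. The next lemma concerns cusp forms which are not hypercuspidal in the sense of \cite{PS}.

\begin{lema}\label{hyper}
Let $X=W_{2m}$ and $Y=Y_0\oplus H^{2m-1}$, with $\dim Y_0\le1$. If some $\varphi\in\sigma$ has a non-zero constant term $\varphi_Z$ along $Z$, then $\Theta_Y(\sigma)\ne0$.
\end{lema}
\begin{proof}
We may assume $\varphi_Z(1)\ne0$. In the mixed model the kernel at $h=1$ is
\[
\vartheta_0(g)\sum_{x\in X(F)^{2m-1}}\phi(g^{-1}x),
\]
where $\vartheta_0$ is a theta function for $Y_0$. Choose the Schwartz function defining $\vartheta_0$ so that $0$ is the only rational point in its support. Then $(\vartheta_0\overline\varphi)_Z(1)\ne0$.

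Let $x_0$ be a basis of the hyperplane fixed by $Z$. At one finite place, take $\phi$ supported on linearly independent tuples. The subgroup $\wedge^2F^{2m-1}$ of $O(Y)$ acts through the Gram matrix of $x$. Take the Fourier coefficient of the lift at the Gram matrix of $x_0$. By Witt's theorem only the orbit of $x_0$ contributes, and its stabilizer is $Z$. So this coefficient is the absolutely convergent integral
\[
\int_{Z(\A)\backslash Sp_{2m}(\A)}\phi(g^{-1}x_0)\,(\vartheta_0\overline\varphi)_Z(g)\,dg .
\]
The orbit is closed in the variety of independent tuples. Impose linear independence modulo $v$ at more and more finite places $v$. By dominated convergence, $\phi(g^{-1}x_0)$ may be replaced in the limit by a non-negative function supported in an arbitrarily small neighbourhood of $1$. Hence the integral is non-zero for some $\phi$.
\end{proof}

\begin{prop}\label{real}
If $F$ has a real place $w$, some space $Y$ with connected isometry group $G$ has property $(P_\beta)$.
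\end{prop}
\begin{proof}
Let $G=Sp_{2n}$. Take $X$ quadratic, definite at $w$, of dimension $2n+1-\beta\in\{n,n+1\}$. The representation $\wedge^n(X_w\otimes\C)$ of $O(X_w)$ occurs in $\cS(X_w^r)$ if and only if $r\ge n$. Lemma \ref{glob} with $S=\{w\}$, followed by (G1), gives the result.

Let $G$ be orthogonal. Put $m=\lceil n/2\rceil$, $k=2m-n\in\{0,1\}$ and $X=W_{2m}$. Let $Y$ be split, of signature $(n,n+\delta)$ at $w$. The jump of $(X,Y)$ is $\beta$. Let $V'=V''\oplus H^k$, where $V''$ is positive definite at $w$, of large dimension congruent to $\delta$ modulo $2$. Lemma \ref{aux} gives a generic supercuspidal representation $\sigma_0$ which occurs with $V'$ at a finite place $v_0$. Lemma \ref{glob} then gives a cuspidal $\sigma$ on $G(X)$ with $\Theta_{V'}(\sigma)\ne0$.

\emph{Non-vanishing.} If $k=0$, then $\Theta_Y(\sigma)\ne0$ by (G1). If $k=1$, we refine the choice of $\sigma$. In the model $\cS(V'^m)$, the constant term of $\vartheta_\phi$ along $Z$ at $(1,1)$ is the sum of $\phi$ over the rational points of the cone
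\[
C=\{y:\langle y_1,y_1\rangle=0\}.
\]
Since $m\ge2$, Whittaker characters are trivial on $Z$, so $\sigma_0$ has non-zero $Z$-coinvariants. Moreover $\sigma_0$ is a direct summand of the local Weil representation, whose $Z$-coinvariants are $\cS(C(F_{v_0}))$. So some $\phi_{v_0}$ in the $\sigma_0$-part does not vanish on $C(F_{v_0})$. As $V'$ is isotropic, $C(F)$ is dense in $C(F_{v_0})$. The proof of Lemma \ref{glob}, with $y_0\in C(F)$, now gives a cuspidal $\vartheta_\phi(\cdot,1)$ with non-zero constant term along $Z$. The same is true of one of its irreducible components $\sigma$. Lemma \ref{hyper} gives $\Theta_Y(\sigma)\ne0$.

\emph{Cuspidality.} Suppose that $\sigma_w$ occurs with a space of signature $(p,p+\delta)$, with $p<n$. It is unitary and also occurs with $V'_w$. So the trivial representation of $Sp_{2m}(\R)$ occurs with the difference of these two spaces. That difference has signature $(P,Q)$, where $Q=k+p<2m$ and $a=(P-Q)/2$ is an integer at least $2$. By \cite{Ho}, the trivial $U(m)$-type then occurs in the joint harmonics. By \cite{KV}, it must be paired with a representation of $O(Q)$ whose Young diagram has $m$ rows of length $a$. The first two columns of such a diagram have total length at most $Q$. This gives $2m\le Q$, a contradiction. Hence the earlier lifts vanish, and (G1) applies.
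\end{proof}

Theorem \ref{bound} and Propositions \ref{imag} and \ref{real} give our main result.

\begin{teo}\label{main}
Let $F$ be a number field, let $n\ge4$, and let $G$ be the split group $SO_{2n}$, $SO_{2n+1}$ or $Sp_{2n}$. Then $\theta(G,F)=(\beta-1)/2$, which is the number given in \eqref{table}. More precisely:
\begin{enumerate}
\item every cuspidal representation satisfies $e(\pi_v)\le(\beta-1)/2$ at every unramified finite place;
\item there is a cuspidal representation whose Hecke matrix contains a string $\pm1[\beta]$ at almost every place.
\end{enumerate}
\end{teo}

\begin{obs}
Granting Arthur's classification, $\beta$ is exactly the size of the largest block in a cuspidal parameter. Indeed, Corollary \ref{blocks} bounds the blocks by $\beta$. The exponents of the $\tau_i$ are less than $\frac12$ by \cite{JS}, so the representation in (2) has a block of size greater than $\beta-1$.
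\end{obs}

\section{Everywhere unramified representations}
In this section only, we assume the following part of \cite[Theorem 1.5.2]{Ar}, for the three families of groups in all ranks.

\begin{itemize}
\item[(A)] Almost all Hecke matrices of a discrete automorphic representation are those of a parameter \eqref{param} with pairwise distinct summands, in which $\tau_i$ is orthogonal if $b_i$ is good and symplectic otherwise.
\end{itemize}

We call $\pi$ \emph{everywhere unramified} if it is spherical at all places, the archimedean ones included. At an archimedean place, $e(\pi_v)$ denotes the largest $|\mathrm{Re}\,s_i|$, where $\pi_v$ is the spherical constituent of the principal series of $(|\cdot|_v^{s_1},\dots,|\cdot|_v^{s_n})$. All $L$-functions are complete. The role of the central values below was brought out by M\oe glin in her study of the residual spectrum \cite{Mo08}.

\begin{teo}\label{unram}
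Assume {\rm(A)}. Let $\pi$ be an everywhere unramified cuspidal representation of $G(\A)$, with parameter \eqref{param}. For each $i$ with $b_i\ge2$ there is $j$ such that
\[
b_j=b_i-1\qquad\text{and}\qquad L(\tfrac12,\tau_i\times\tau_j)=0 .
\]
Consequently $e(\pi_v)<\sqrt{N/3}$ at every place $v$.
\end{teo}
\begin{proof}
We first check that $\psi$ describes $\pi_v$ at every place. Fix a finite place $v_0$. By \cite[Theorem 0.1 and \S2]{CFK}, there is an automorphic representation of $GL_N$ whose component at each $v\ne v_0$, finite or not, is the local transfer of $\pi_v$. By \cite{La79} and \cite{JS}, it is a constituent of the representation induced from the $\tau_j|\det|^x$, where $x=\frac{b_j-1}2,\dots,\frac{1-b_j}2$. So for $v\ne v_0$ the $\tau_{j,v}$ are spherical, and the parameter of $\pi_v$ is that of $\psi_v$. A second choice of $v_0$ covers the remaining place.

Put $\tau=\tau_i$, $b=b_i$ and $s_0=(b-1)/2>0$. Consider the spherical Eisenstein series induced from the cuspidal representation $\tau|\det|^s\otimes\pi$ of $GL_{a_i}\times G$, on the group of the same family and rank $n+a_i$. By \cite{La71}, the intertwining operator in its constant term acts on the spherical vector, up to a non-zero constant, by
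\[
c(s)=\frac{L(2s,\tau,\rho)}{L(2s+1,\tau,\rho)}\ \prod_j\frac{L(s-\frac{b_j-1}2,\tau\times\tau_j)}{L(s+\frac{b_j+1}2,\tau\times\tau_j)} .
\]
Here $\rho=\mathrm{Sym}^2$ for $SO_{2n+1}$, and $\rho=\wedge^2$ otherwise.

At $s_0$ all the denominators are finite and non-zero, by absolute convergence. The factor $L(2s,\tau,\rho)$ is non-zero there if $b\ge3$, and has a pole if $b=2$. The other numerators are the values $L(\frac{b-b_j}2,\tau\times\tau_j)$. The one with $j=i$ is a pole, since the complete function $L(s,\tau\times\tau)$ has a pole at $0$. Complete Rankin--Selberg $L$-functions have no zeros outside $0<\mathrm{Re}\,s<1$, by \cite{JS}, \cite{Sh} and the functional equation. So if there is no $j$ as in the statement, $c(s)$ has a pole at $s_0$.

In that case the Eisenstein series has a pole at $s_0$. Its leading Laurent coefficient has $-s_0$ as its only cuspidal exponent, so it is square integrable \cite[I.4.11]{MW95}. Its Hecke matrices are those of
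\begin{equation}\label{bad}
\psi\boxplus\tau|\det|^{s_0}\boxplus\tau|\det|^{-s_0}.
\end{equation}
For an isobaric sum, let $\mu(x)$ be the multiplicity of $\tau|\det|^x$; by \cite{JS} it is determined by almost all Hecke matrices. For a parameter as in (A), the number $\mu(s_0)-\mu(s_0+1)$ is the multiplicity of $\tau\otimes sp_b$, hence is at most $1$. For \eqref{bad} it equals $2$. This contradiction proves the first assertion.

Let $B=\max b_i$. We have shown that each of $1,\dots,B$ is some $b_j$. Moreover $a_j\ge2$ when $b_j$ is not good. Hence
\[
N\ge\frac{B(B+1)}2+s(B-1)\ge\frac{3B^2}4 .
\]
The exponents of the $\tau_{j,v}$ are less than $\frac12$ by \cite{JS}. Therefore $e(\pi_v)<B/2\le\sqrt{N/3}$.
\end{proof}

\begin{obs}
If none of the values $L(\frac12,\tau_i\times\tau_j)$ vanishes, the theorem gives $b_i=1$ for all $i$, and so $e(\pi_v)<\frac12$. We have not proved a converse to Theorem \ref{unram}, and we do not determine the optimal exponent for everywhere unramified forms.
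\end{obs}

\end{document}
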